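\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,dsfont,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathds{1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The periodic tiling conjecture for integral self-affine tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52C22; Secondary 11A63, 28A80, 37B52}
\keywords{self-affine tiles, periodic tilings, self-replicating tilings, spectral measures}

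\begin{abstract}
Lagarias and Wang conjectured in 1996 that every integral self-affine tile in $\R^n$ has a fully periodic tiling set contained in $\Z^n$. This was known for standard digit sets and for $n\le2$, the planar case being a recent theorem of An and He. We prove the conjecture in every dimension. The proof shows that the tilings generated by inflation split into slabs along a flag of invariant rational subspaces, and that the slabs can be reassembled periodically. When the characteristic polynomial of the matrix is irreducible, we obtain a tiling that is both fully periodic and self-replicating.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Self-affine tiles}
Fix a matrix $\A\in M_n(\Z)$ whose eigenvalues all lie outside the closed unit disk, and a set $\D\subset\Z^n$ of $m=|\det\A|$ digits. Exactly one nonempty compact set $T=T(\A,\D)$ satisfies $\A T=T+\D$. Iteration gives
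$$
\A^kT=T+\D_k,\qquad \D_k:=\D+\A\D+\cdots+\A^{k-1}\D .
$$
If $T$ has positive measure, it is called an \emph{integral self-affine tile}, and $\D$ a \emph{tile digit set}. Such a tile always has a \emph{tiling set} $\J\subset\Z^n$, meaning that the translates $T+x$, $x\in\J$, cover $\R^n$ and overlap in null sets \cite{LW2}.

Complete residue systems modulo $\A\Z^n$ are tile digit sets \cite{Ba}; they are called \emph{standard}. Nonstandard digit sets were studied through product forms and their generalizations \cite{LW1,LR,LLR}. Li and Rao \cite{LiRao} introduced the skew-product form and used it to describe the tile digit sets on the line. An and He \cite{AH} then proved, in every dimension, that $T$ is a tile exactly when some $\D_N$ has skew-product form with respect to $\A^N$. The present paper concerns the tilings themselves.

\subsection{Periodic tilings}
A tiling set $\J$ is \emph{fully periodic} if it is invariant under a lattice of rank $n$, and \emph{self-replicating} if $\J=\A\J+\D$. Bounded tiles of the line tile periodically \cite{LW3}. Greenfeld and Tao \cite{GT24} found tiles in high dimension with no fully periodic tiling, and a three-dimensional example has since been given \cite{OAI}. For self-affine tiles the following problem has remained open.

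\begin{conjecture}[Lagarias and Wang {\cite[Conjecture 1.1]{LW1}}]\label{conj}
For each integral self-affine tile in $\R^n$, some tiling set $\J\subset\Z^n$ is fully periodic.
\end{conjecture}

The case $n=1$ follows from the work of Kenyon \cite{Ke} and of Lau and Rao \cite{LR}. For standard digit sets, Lagarias and Wang \cite{LW4} obtained a lattice tiling in every dimension. The closest work to ours is that of An and He \cite{AH}. They produced a fully periodic self-replicating \emph{multiple} tiling for every $n$, and they proved Conjecture~\ref{conj} for $n=2$. Their planar proof applies a theorem of Greenfeld and Tao \cite{GT25} about arbitrary convolution equations on $\Z^2$. By the counterexamples above, that route is closed in higher dimensions.

\subsection{Main results}
We prove Conjecture~\ref{conj} with no restriction on the dimension, the matrix or the digits.

\begin{theorem}\label{main}
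Every integral self-affine tile $T(\A,\D)\subset\R^n$ has a fully periodic tiling set contained in $\Z^n$.
\end{theorem}

We deduce this from a description of the tilings produced by inflation. The \emph{hull} $\Omega$ is the set of tiling sets $\J\subset\Z^n$ such that every finite subset of $\J$ lies in a translate of some $\D_k$. A subspace $V\subset\R^n$ is \emph{rational} if it is spanned by $V_\Z:=V\cap\Z^n$.

\begin{theorem}[Slab decomposition]\label{flag}
Let $T(\A,\D)$ be an integral self-affine tile. There are $\A$-invariant rational subspaces
$$
\R^n=V_0\supsetneq V_1\supsetneq\cdots\supsetneq V_s=\{0\}
$$
and integers $L,M\ge1$ such that, for every $\J\in\Omega$ and $0\le i<s$:
\begin{enumerate}
\item[(i)] $\J$ is a disjoint union of sets $C$, each meeting at most $L$ cosets of $V_i$ and satisfying $T+C=T+C+V_i$;
\item[(ii)] $\J+V_{i+1}$ is invariant under translation by $M(V_i\cap\Z^n)$.
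\end{enumerate}
\end{theorem}

Thus $\R^n$ is divided periodically into slabs parallel to $V_1$, each of these is divided periodically into slabs parallel to $V_2$, and so on. The tiling may fail to be fully periodic, because congruent slabs may be filled differently. To prove Theorem~\ref{main} we copy one filling for each orbit of slabs. This generally destroys self-replication, and Example~\ref{ex} shows that the loss is unavoidable. For irreducible matrices there is no loss, which extends the one-dimensional result of \cite{Ke,LR}.

\begin{corollary}\label{irr}
Let $T(\A,\D)$ be an integral self-affine tile with $0\in\D$. If the characteristic polynomial of $\A$ is irreducible over $\mathbb Q$, then $T$ has a fully periodic self-replicating tiling set in $\Z^n$.
\end{corollary}

Each step of the flag is found from the spectral measure of the hull. If that measure has infinite support, we choose a smallest invariant coset of a subtorus on which it still has infinite support. The coset determines a subspace $U$ and a character $\chi$ of $U_\Z$. Minimality makes $\J+U$ periodic. We then show that tiles whose projections along $U$ overlap have their relative $\chi$-phase locked. Infinite chains of overlaps would give the phase a new period, contradicting minimality. So the chains are bounded, and they form the slabs.

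Several ingredients come from earlier work. Invariant cosets of subtori occur in the theorem of Cerveau, Conze and Raugi \cite{CCR}, on which the standard case \cite{LW4} rests. Lemma~\ref{dilation} adapts the dilation lemma and its spectral consequence \cite{Ti,Bh,GT21}. Lemma~\ref{coincidence} is a projected version of overlap coincidence \cite{So}. Integer fibers and a Noetherian argument on the torus are also used in \cite{AH}. Sections~\ref{s2}--\ref{s5} quote only \cite[Theorem 1.1]{LW2} and textbook ergodic theory.

Section~\ref{s2} introduces the hull, its measure and its clusters. Section~\ref{s3} proves the locking property, and Section~\ref{s4} studies the spectral measure. The main results are proved in Section~\ref{s5}. Section~\ref{s6} contains examples and further consequences, including an explicit value of $N$ in the theorem of An and He.

\section{Preliminaries}\label{s2}

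From now on $T=T(\A,\D)$ is an integral self-affine tile. By \cite[Theorem 1.1]{LW2}, $T$ is the closure of its interior $T^\circ$, its boundary is null, and $\#\D_k=m^k$ for all $k$.

\subsection{The hull}
Call $P\subset\Z^n$ a \emph{packing} if the sets $T^\circ+x$, $x\in P$, are pairwise disjoint. Tiling sets in $\Z^n$ are packings, and so is $\D_k$, since $|T+\D_k|=m^k|T|$. For a packing $P$,
\begin{equation}\label{pack}
Q\subset P,\quad x\in P,\quad (T^\circ+x)\cap(T+Q)\ne\emptyset\quad\Longrightarrow\quad x\in Q .
\end{equation}
Put $\sigma\J=\A\J+\D$. If $\J$ is a tiling set, so is $\sigma^k\J=\A^k\J+\D_k$, and this sum is direct. Let $\Delta=\bigcup_k(\D_k-\D_k)$. Then
\begin{equation}\label{delta}
\J-\J\subset\Delta\quad(\J\in\Omega),\qquad \A^k\Delta+\D_k-\D_k\subset\Delta .
\end{equation}
We give $\Omega\subset\{0,1\}^{\Z^n}$ the product topology.

\begin{lemma}\label{hull}
The hull is nonempty, compact, and invariant under $\sigma$ and integer translations. Every $\J\in\Omega$ contains a translate of every $\D_k$, and its translates are dense in $\Omega$.
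\end{lemma}

\begin{proof}
Compactness and invariance follow from the definition. Choose $a_k\in\Z^n$ so that $\A^kT-a_k$ contains a ball about $0$ whose radius tends to infinity. Any limit point of the sets $\D_k-a_k$ belongs to $\Omega$.

Let $x\in\J\in\Omega$, and take a finite $Q\subset\J$ with $T+Q\supset T+x+\D_k-\D_k$. Then $x\in Q\subset a+\D_l$ for some $a$ and some $l\ge k$. The packing $a+\D_l$ is a union of translates of $\D_k$. By \eqref{pack}, the one containing $x$ lies in $Q$.

Finally, let $\J'\in\Omega$ and let $E\subset\Z^n$ be finite. Take a finite $Q\subset\J'$ with $T+Q\supset T+E$. By what was just proved, a translate of $\J$ contains $Q$. It agrees with $\J'$ on $E$ by \eqref{pack}.
\end{proof}

\subsection{An invariant measure}
On the compact convex set of translation-invariant probability measures on $\Omega$, consider the continuous affine map that sends $\nu$ to the law of $\sigma\J-a$. Here $\J$ has law $\nu$ and $a$ is an independent uniform element of a complete residue system modulo $\A\Z^n$. Since $\sigma(\J-x)=\sigma\J-\A x$, the new law is translation invariant and does not depend on the residue system. By the Markov--Kakutani theorem the map has a fixed point $\nu$, which we keep throughout. For every bounded Borel function $\phi$ and every complete residue system $\mathcal R$ modulo $\A^k\Z^n$,
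\begin{equation}\label{stat}
\int\phi\,d\nu=\frac1{m^k}\sum_{a\in\mathcal R}\int\phi(\sigma^k\J-a)\,d\nu(\J).
\end{equation}
In particular, $\sigma^{-k}$ takes null sets to null sets. By Lemma~\ref{hull}, nonempty open sets have positive measure.

Write $(S_x\phi)(\J)=\phi(\J-x)$ and $f(\J)=\one_\J(0)$, so that $S_xf(\J)=\one_\J(x)$. Let $U$ be a rational subspace and $\chi$ a character of $U_\Z$. For finite $\Phi\subset U_\Z$ put
$$
M_\Phi(\J)=\frac1{\#\Phi}\sum_{y\in\Phi}\overline{\chi(y)}\,\one_\J(y).
$$
By the mean ergodic theorem, $M_\Phi$ converges in $L^2(\nu)$ along every F{\o}lner sequence in $U_\Z$. The limit $f_\chi$ is the orthogonal projection of $f$ onto the functions with $S_y\phi=\chi(y)\phi$ for all $y\in U_\Z$. We write $f_1$ for the projection corresponding to the trivial character.

\subsection{Clusters}
Let $V$ be a rational subspace. Two points $x,x'\in\Z^n$ are \emph{$V$-adjacent} if
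$$
x-x'\in T^\circ-T^\circ+V .
$$
The connected components of $\J\in\Omega$ for this relation are its \emph{$V$-clusters}. If $U\subset V$, each $U$-cluster lies in a $V$-cluster. Adjacency depends only on $x-x'$ modulo $V$, and points in the same coset of $V$ are adjacent. Hence a translation in $\Z^n$ that preserves $\J+V$ permutes the sets $C+V$, where $C$ runs over the $V$-clusters.

\begin{lemma}\label{slab}
A set $Q\subset\J$ is a union of $V$-clusters if and only if $T+Q=T+Q+V$.
\end{lemma}

\begin{proof}
Suppose $Q$ is a union of clusters. If a tile $T+x$, $x\in\J$, meets the open set $T^\circ+Q+V$, then so does $T^\circ+x$, and hence $x\in Q$. Thus $T^\circ+Q+V\subset T+Q$, and we take closures. The converse follows from \eqref{pack}.
\end{proof}

\begin{definition}
The \emph{width} of a set along $V$ is the number of cosets of $V$ that it meets. A rational subspace $V$ is \emph{splitting} if the $V$-clusters of all $\J\in\Omega$ have uniformly bounded width along $V$.
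\end{definition}

Both $\R^n$ and $\{0\}$ are splitting. By the definition of $\Omega$, a rational subspace is splitting as soon as the connected subsets of the sets $\D_k$ have uniformly bounded width.

\section{The locking property}\label{s3}

In this section $U$ is a rational subspace with $\A^pU=U$ for some $p\ge1$, and $\chi$ is a character of $U_\Z$ with $\chi\circ\A^p=\chi$. We first show that a nonzero $f_\chi$ allows no cancellation within a coset of $U$.

\begin{lemma}\label{nocancel}
If $f_\chi\neq0$, then $\chi(v)=1$ for all $v\in\Delta\cap U$.
\end{lemma}

\begin{proof}
Let $v\ne0$, and write $v=d'-d$ with $d,d'\in\D_k$ and $p\mid k$. Choose complete residue systems $\mathcal R$ for $\Z^n/\A^k\Z^n$ and $\mathcal B\ni0$ for $U_\Z/\A^kU_\Z$. For $a\in\mathcal R$ let
$$
I_a=\{(b,e,x)\in\mathcal B\times\D_k\times\Z^n:\ \A^kx+e=a+b\}.
$$
Each pair $(b,e)$ determines $a$ and $x$, so $\sum_a\#I_a=m^k\#\mathcal B$. Since the sum $\A^k\J+\D_k$ is direct and $\chi\circ\A^k=\chi$,
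$$
M_{\A^k\Phi+\mathcal B}(\sigma^k\J-a)=\frac1{\#\mathcal B}\sum_{(b,e,x)\in I_a}\overline{\chi(b)}\,M_\Phi(\J-x).
$$
Let $\Phi$ run through a F{\o}lner sequence; then $\A^k\Phi+\mathcal B$ is one too. Applying \eqref{stat} to $|M_{\A^k\Phi+\mathcal B}|$ and passing to the limit gives
$$
\|f_\chi\|_1=\frac1{m^k\#\mathcal B}\sum_{a\in\mathcal R}\Big\|\sum_{(b,e,x)\in I_a}\overline{\chi(b)}\,S_xf_\chi\Big\|_1 .
$$
The right side involves $m^k\#\mathcal B$ functions, each of norm $\|f_\chi\|_1$. So the triangle inequality is an equality for every $a$.

Choose $a,x$ with $(0,d,x)\in I_a$, and write $v=b-\A^ky$ with $b\in\mathcal B$, $y\in U_\Z$. Then $(b,d',x+y)$ is another element of $I_a$. The two corresponding terms are
$$
S_xf_\chi\qquad\text{and}\qquad\overline{\chi(b)}\chi(y)S_xf_\chi=\overline{\chi(v)}S_xf_\chi .
$$
Equality forces $|1+\overline{\chi(v)}|=2$, that is, $\chi(v)=1$.
\end{proof}

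Next, two adjacent tiles have descendants in a common coset of $U$.

\begin{lemma}\label{coincidence}
If $v\in\Delta\cap(T^\circ-T^\circ+U)$, then $\A^kv+\D_k-\D_k$ meets $U$ for some positive multiple $k$ of $p$.
\end{lemma}

\begin{proof}
Suppose not. Choose $u\in U$ and a closed ball $B$ of diameter less than $1$ with $B\subset T^\circ$ and $B+u\subset T^\circ+v$. For $p\mid k$, choose $u_k\in U_\Z$ at bounded distance from $\A^ku$, and put $G_k=\D_k\cap\A^kB$. Let $B'$ be the concentric ball of half the radius. For large $k$ the tiles $T+z$, $z\in G_k$, cover $\A^kB'$. Hence $\#G_k\ge cm^k$, where $c=|B'|/|T|$. The points of $G_k$ are distinct modulo $\A^k\Z^n$.

Call $z\in\Z^n$ \emph{$r$-isolated for $\J$} if $\J$ meets $z+U$, but at no point within distance $r$ of $z$. The probability $\beta(r)$ that $0$ is $r$-isolated tends to $0$ as $r\to\infty$. The open set $E=\{\J:0,v\in\J\}$ is nonempty by Lemma~\ref{hull}, so $\nu(E)>0$.

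Fix $r$, let $k$ be a large multiple of $p$, and take $\J\in E$ and $z\in G_k$. Then $z\in\sigma^k\J$, so $\sigma^k\J$ meets $z+u_k+U$. If $z'\in\sigma^k\J$ is within distance $r$ of $z+u_k$, then
$$
T+z'\subset\A^k(T+v)=T+\A^kv+\D_k,
$$
because $B+u\subset T^\circ+v$ and $\A^{-k}\to0$. By \eqref{pack}, $z'\in\A^kv+\D_k$, and our supposition gives $z'-z\notin U$. Thus $z+u_k$ is $r$-isolated for $\sigma^k\J$.

Now apply \eqref{stat} with a residue system containing $G_k+u_k$. We obtain $\beta(r)\ge c\,\nu(E)$ for every $r$, a contradiction.
\end{proof}

\begin{proposition}[Locking]\label{lock}
Suppose $f_\chi\ne0$. If $v,v'\in\Delta$, $v-v'\in U$ and $v\in T^\circ-T^\circ+U$, then $\chi(v-v')=1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{coincidence}, $\A^kv+e\in U$ for some multiple $k$ of $p$ and some $e\in\D_k-\D_k$. By \eqref{delta}, both $\A^kv+e$ and $\A^kv'+e$ lie in $\Delta\cap U$. Lemma~\ref{nocancel} gives $\chi(v-v')=\chi(\A^k(v-v'))=1$.
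\end{proof}

\section{The spectrum along a splitting subspace}\label{s4}

\subsection{A convolution identity}
Fix $y_0\in T^\circ$ such that $y_0+\Z^n$ avoids $\partial T$, and consider the nonempty finite fiber $F=\{z\in\Z^n:y_0+z\in T\}$. For every packing $Q$,
\begin{equation}\label{fiber}
(\one_F*\one_Q)(z)=\one_{T+Q}(y_0+z),\qquad z\in\Z^n .
\end{equation}

\begin{lemma}\label{conv}
Let $V$ be splitting, and let $Q,Q'$ be unions of $V$-clusters of $\J,\J'\in\Omega$, respectively.
\begin{enumerate}
\item[(i)] There is a nonzero finitely supported $g:V_\Z\to\Z_{\ge0}$, independent of $\J$ and $Q$, such that $g*\one_Q$ is $V_\Z$-invariant. In particular, its support is $Q+V_\Z$.
\item[(ii)] If $Q,Q'$ have finite width and $T+Q=T+Q'$ up to a null set, then $Q+V=Q'+V$.
\item[(iii)] If $\lambda\in\Z^n$ preserves $\J+V$ for one $\J\in\Omega$, it does so for all.
\end{enumerate}
\end{lemma}

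\begin{proof}
Order the free abelian group $\Z^n/V_\Z$ lexicographically. Translate the part of $F$ in its highest coset to a set $F_0\subset V_\Z$. Suppose that $h\neq0$ is a function on $\Z^n$ whose support has finite width, and that $\one_F*h=0$. Looking at the highest coset that can contribute to this convolution, we find that
\begin{equation}\label{top}
\one_{F_0}*h=0\quad\text{on the highest coset meeting }\supp h .
\end{equation}
So the support of $\one_{F_0}*h$ has smaller width, and this function is again annihilated by $\one_F$.

Let $L$ bound the widths of the clusters, and let $g$ be the $L$-fold convolution power of $\one_{F_0}$. For a cluster $C$ and $v\in V_\Z$, Lemma~\ref{slab} and \eqref{fiber} show that $\one_F$ annihilates $h=\one_{C+v}-\one_C$. Hence $g*h=0$. Summing over clusters proves (i).

In (ii), the sets $T+Q$ and $T+Q'$ are closures of open sets, so they are equal. Then $h=g*(\one_Q-\one_{Q'})$ is $V_\Z$-invariant and is annihilated by $\one_F$. Since $\one_{F_0}*h=(\#F_0)h$, \eqref{top} forces $h=0$. Now compare supports.

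The condition in (iii) says that $\lambda$ preserves $\supp(g*\one_\J)$. It is closed and translation invariant, so Lemma~\ref{hull} applies.
\end{proof}

\subsection{The spectral measure}
For the rest of this section, $V\ne\{0\}$ is an $\A$-invariant splitting subspace. Let $\mathbb G$ be the torus of characters of $V_\Z$, and let $\mu$ be the measure on $\mathbb G$ defined by
$$
\int\xi(x)\,d\mu(\xi)=\langle S_xf,f\rangle,\qquad x\in V_\Z .
$$
Put $\tau\xi=\xi\circ\A$. This is a surjective endomorphism of $\mathbb G$ with finite kernel.

\begin{lemma}\label{ac}
We have $\tau_*\mu\le m^2\mu$.
\end{lemma}

\begin{proof}
Let $P(\xi)=\sum_{x\in V_\Z}c_x\xi(x)$ be a trigonometric polynomial. By \eqref{stat},
$$
\int|P\circ\tau|^2d\mu=\frac1m\sum_{a\in\mathcal R}\int\Big|\sum_xc_x\one_{\sigma\J}(a+\A x)\Big|^2d\nu(\J).
$$
Here $\one_{\sigma\J}(a+\A x)=\sum_y\one_\J(y+x)$, where $y$ runs over the at most $m$ integer points with $a-\A y\in\D$. So the right side is at most $m^2\int|P|^2d\mu$. The lemma follows by approximation.
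\end{proof}

\begin{lemma}\label{dilation}
There are a finite set $K\subset V_\Z$ and an integer $q\ge1$ such that every $\xi\in\supp\mu\setminus\{1\}$ satisfies $\xi(v)\ne1=\xi(v)^q$ for some $v\in K$.
\end{lemma}

\begin{proof}
Take $g$ from Lemma~\ref{conv}, and put $\gamma=\sum_zg(z)$, $q=\gamma!$ and $g_t=\sum_zg(z)\delta_{tz}$. Suppose $g_t*\one_\J$ is $V_\Z$-invariant, and let $\ell>\gamma$ be prime. The $\ell$-fold convolution power of $g_t$ is congruent to $g_{t\ell}$ modulo $\ell$. Hence $g_{t\ell}*\one_\J$ is $V_\Z$-invariant modulo $\ell$. Its values lie in $[0,\gamma]$, so it is $V_\Z$-invariant. By induction, $g_t*\one_\J$ is $V_\Z$-invariant for all $\J\in\Omega$ and all $t\geq1$ coprime to $q$.

It follows that every $\xi\in\supp\mu\setminus\{1\}$ satisfies $\sum_zg(z)\xi(z)^t=0$ for these $t$. Fix $z_0\in\supp g$, divide by $\xi(z_0)^t$, and average over $t=1,1+q,1+2q,\dots$. This gives
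$$
\sum_{z:\ \xi(z-z_0)^q=1}g(z)\,\xi(z-z_0)=0 .
$$
Since $g\ge0$ and $g(z_0)>0$, some $z\in\supp g$ in this sum has $\xi(z-z_0)\ne1$. Take $K=\supp g-z_0$.
\end{proof}

\subsection{A minimal flat}
By a \emph{flat} we mean a coset of a subtorus of $\mathbb G$; points are included. The flats are the sets
$$
Z(U,\chi)=\{\xi\in\mathbb G:\ \xi|_{U_\Z}=\chi\},
$$
where $U\subset V$ is rational and $\chi$ is a character of $U_\Z$. The spectral measure of $f_\chi$ for the action of $V_\Z$ is the restriction of $\mu$ to $Z(U,\chi)$. We write $\Sigma(Z)$ for the support of the restriction of $\mu$ to a flat $Z$.

If a flat $Z$ is not contained in a flat $Z'$, then $Z\cap Z'$ is a finite union of flats of dimension less than $\dim Z$. Consequently, a flat covered by finitely many flats lies in one of them, and the finite unions of flats are closed under intersection and satisfy the descending chain condition. So each subset of $\mathbb G$ lies in a smallest such union. We call a set \emph{thin in $Z$} if it is covered by finitely many flats, none of which contains $Z$.

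The image of a flat under $\tau$ is a flat of the same dimension, and its preimage is a finite union of flats. We call $Z=Z(U,\chi)$ \emph{periodic} if $\tau^pZ=Z$ for some $p\ge1$. In that case $\A^pU=U$ and $\chi\circ\A^p=\chi$, and $\chi$ has finite order because $\A^p-I$ is nonsingular. Lemma~\ref{ac} also gives
\begin{equation}\label{forward}
\tau^p\Sigma(Z)\subset\Sigma(Z).
\end{equation}
Indeed, let $\xi\in\Sigma(Z)$ and let $O$ be a neighborhood of $\tau^p\xi$. Then $\tau^{-p}(Z\cap O)$ contains $Z\cap\tau^{-p}O$, which has positive measure, so $\mu(Z\cap O)>0$.

\begin{lemma}\label{minimal}
\begin{enumerate}
\item[(i)] If $Z$ is periodic and $\Sigma(Z)$ is finite, every element of $\Sigma(Z)$ has finite order.
\item[(ii)] If $\supp\mu$ is infinite, there is a periodic flat $Z=Z(U,\chi)$, with $U\ne V$, such that $\Sigma(Z(U,1))$ is finite and $\Sigma(Z)$ is not thin in $Z$.
\end{enumerate}
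\end{lemma}

\begin{proof}
In (i), each $\xi\in\Sigma(Z)$ satisfies $\xi\circ\A^k=\xi\circ\A^l$ for some $k\ne l$, by \eqref{forward}. The matrix $\A^k-\A^l$ is nonsingular, so $\xi$ has finite order.

For (ii), choose $Z=Z(U,\chi)$ of least dimension among the periodic flats for which $\Sigma(Z)$ is infinite. There is such a flat, namely $\mathbb G$. Clearly $\dim Z\ge1$, so $U\ne V$. We claim that
\begin{quote}
if $Z'$ is periodic, $\dim Z'=\dim Z$ and $\Sigma(Z')$ is thin in $Z'$, then $\Sigma(Z')$ is finite.
\end{quote}
Suppose that $\Sigma=\Sigma(Z')$ is infinite, and let $\tau^pZ'=Z'$. Let $Y=Y_1\cup\dots\cup Y_r$ be the smallest finite union of flats containing $\Sigma$, written without redundant terms. By thinness, every $Y_j$ has dimension less than $\dim Z$. By \eqref{forward}, $\Sigma\subset\tau^{-p}Y$, and so $\tau^pY\subset Y$. Thus $\tau^p$ maps the finite set of those $Y_j$ of largest dimension into itself. One of them, say $Y_1$, is therefore periodic, and $\dim Y_1\ge1$.

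The set $\Sigma\setminus\bigcup_{j>1}Y_j$ is infinite, since otherwise $Y_1$ could be replaced by finitely many points. Near each of its points, the restriction of $\mu$ to $Z'$ is carried by $Y_1$. Hence $\Sigma(Y_1)$ is infinite. This contradicts the choice of $Z$ and proves the claim.

The claim with $Z'=Z$ shows that $\Sigma(Z)$ is not thin in $Z$. The flat $H=Z(U,1)$ is periodic and has the same dimension as $Z$. By Lemma~\ref{dilation}, $\supp\mu$ is covered by $\{1\}$ and finitely many flats that miss $1$. None of these contains $H$. So $\Sigma(H)$ is thin in $H$, and it is finite by the claim.
\end{proof}

\section{Slab decompositions and periodic tilings}\label{s5}

The next proposition supplies one step of the flag.

\begin{proposition}\label{step}
Let $V\neq\{0\}$ be an $\A$-invariant splitting subspace. There are an $\A$-invariant splitting subspace $W\subsetneq V$ and a subgroup of finite index in $V_\Z$ that preserves $\J+W$ for every $\J\in\Omega$.
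\end{proposition}

\begin{proof}
If $\supp\mu$ is finite, it consists of elements of finite order by Lemma~\ref{minimal}(i). Their common kernel fixes $f$, so it preserves almost every $\J$, and hence every $\J\in\Omega$. We can then take $W=\{0\}$.

Otherwise take $Z=Z(U,\chi)$ from Lemma~\ref{minimal}(ii), with $\tau^pZ=Z$. Then $f_\chi\neq0$, so the results of Section~\ref{s3} apply. In Steps 1--4, clusters, adjacency and width refer to $U$ unless stated otherwise.

\medskip
\textbf{Step 1: $\J+U$ is almost surely periodic along $V$.}
By Lemma~\ref{minimal}, the spectral measure of $f_1$ is carried by finitely many characters of finite order. So $f_1$ is fixed by a subgroup $\Lambda$ of finite index in $V_\Z$, and we may assume $U_\Z\subset\Lambda$.

Now $f_1$ is the conditional expectation of $f$ on the $U_\Z$-invariant sets. Hence $f=0$ almost everywhere on the invariant set $\{f_1=0\}$, and so $\J\cap U=\emptyset$ almost everywhere on that set. Conversely, $f_1$ vanishes almost everywhere on $\{\J\cap U=\emptyset\}$. Put
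$$
w_1(x)=f_1(\J-x),\qquad w(x)=f_\chi(\J-x),\qquad x\in\Z^n .
$$
Call $\J$ \emph{good} if the following hold:
\begin{enumerate}
\item[(a)] $w_1$ is $\Lambda$-invariant and its support is $\J+U_\Z$;
\item[(b)] $w(x+y)=\chi(y)w(x)$ for $y\in U_\Z$, and $w$ vanishes outside $\J+U_\Z$;
\item[(c)] $w=w_1$ on $\J$.
\end{enumerate}
Almost every $\J$ is good. For (c), note that if $x,x+y\in\J$ and $y\in U$, then $\chi(y)=1$ by Lemma~\ref{nocancel}, so the averages defining $w(x)$ and $w_1(x)$ agree. By (a), $\Lambda$ preserves $\J+U$ when $\J$ is good.

\medskip
\textbf{Step 2: a dichotomy for clusters.}
Let $L$ bound the widths along $V$ of the $V$-clusters, and put $L'=L\,[V_\Z:\Lambda]$. There is a finite set $\Theta\subset\Lambda\setminus U$ such that, for every cluster $C$ of a good $\J$,
\begin{equation}\label{dich}
C\text{ has width at most }L',\quad\text{or}\quad C+U+\lambda=C+U\text{ for some }\lambda\in\Theta .
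\end{equation}
To see this, let $\pi:\R^n\to\R^n/U$ be the quotient map. The cluster $C$ lies in a $V$-cluster, so it meets at most $L'$ cosets of $\Lambda$. If its width exceeds $L'$, then $\pi(C)$ contains a connected set of $L'+1$ points. Two of them differ by $\pi(\lambda)\ne0$ with $\lambda\in\Lambda$. This difference is bounded independently of $\J$ and $C$, and $\pi(\Lambda)$ is discrete, so $\lambda$ can be taken from a fixed finite set. Translation by $\lambda$ permutes the disjoint sets $C'+U$, where $C'$ runs over the clusters, and $C+U+\lambda$ meets $C+U$. This proves \eqref{dich}. In the second case the width is infinite.

\medskip
\textbf{Step 3: with positive probability, some cluster has finite width.}
Let $\J$ be good, and let $C$ be a cluster with $C+U+\lambda=C+U$, where $\lambda\in\Theta$. For $x\in C$, choose $x'\in C$ with $x+\lambda-x'\in U$, and put
$$
\kappa(x)=\chi(x+\lambda-x').
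$$
If $x_1,x_2\in C$ are adjacent, Proposition~\ref{lock} applied to $v=x_1-x_2$ and $v'=x_1'-x_2'$ gives $\kappa(x_1)=\kappa(x_2)$. So $\kappa$ is constant on $C$. By (a)--(c),
$$
w(x+\lambda)=\kappa\,w(x')=\kappa\,w_1(x')=\kappa\,w_1(x)=\kappa\,w(x),\qquad x\in C .
$$
By (b), the identity $w(x+\lambda)=\kappa w(x)$ extends to $C+U_\Z$. Let $N$ be the order of $\chi$. Then $\kappa^N=1$, so $w\one_{C+U_\Z}$ is invariant under $N\lambda$.

Suppose that almost surely all clusters have infinite width. Since $w=\sum_Cw\one_{C+U_\Z}$, we get
$$
\prod_{\lambda\in\Theta}(S_{N\lambda}-I)\,f_\chi=0 .
$$
Hence $\Sigma(Z)\subset\bigcup_{\lambda\in\Theta}\{\xi:\xi(N\lambda)=1\}$. Each set on the right is a finite union of flats. None of these flats contains $Z$, because $\xi(N\lambda)$ is nonconstant on $Z$ when $\lambda\notin U$. So $\Sigma(Z)$ is thin in $Z$, a contradiction.

\medskip
\textbf{Step 4: $U$ is splitting.}
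By Step 3 and \eqref{stat}, we can choose $\J$ having a cluster $C$ of finite width and such that $\sigma^k\J$ is good for every $k\ge0$. Let $p\mid k$. The set $\A^kC+\D_k$ has finite width, and
$$
T+\A^kC+\D_k=\A^k(T+C)
$$
is invariant under $U$. By Lemma~\ref{slab}, $\A^kC+\D_k$ is a union of clusters of $\sigma^k\J$. These have finite width, so their width is at most $L'$ by \eqref{dich}. Since $\A^kC+\D_k$ contains a translate of $\D_k$, all connected subsets of $\D_k$ have width at most $L'$. As $k$ is arbitrarily large, $U$ is splitting.

\medskip
\textbf{Step 5: passing to an $\A$-invariant subspace.}
Put $U_k=\A^kU$ for $0\le k<p$, and $W=\bigcap_kU_k$. Then $W\subsetneq V$ is rational and $\A$-invariant.

Fix a good $\J$. As $C$ runs over its $U$-clusters, the sets $\A^kC+\D_k$ partition $\sigma^k\J$. Each has width at most $m^kL'$ along $U_k$, and is a union of $U_k$-clusters by Lemma~\ref{slab}. Since $\sigma^k\J$ contains a translate of every $\D_l$, the subspace $U_k$ is splitting. Moreover, $\A^k\Lambda$ preserves $\sigma^k\J+U_k$. By Lemma~\ref{conv}(iii), the finite-index subgroup $\Lambda'=\bigcap_{k<p}\A^k\Lambda$ of $V_\Z$ preserves $\J+U_k$ for all $\J\in\Omega$ and $0\le k<p$.

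Any $\J\in\Omega$ is partitioned by the nonempty sets $Q=\bigcap_kC_k$, where $C_k$ is a $U_k$-cluster. Each $Q$ is a union of $W$-clusters. Its width along $W$ is at most the product of the widths of the $C_k$, so $W$ is splitting.

Up to a null set, $T+Q=\bigcap_k(T+C_k)$. For $\lambda\in\Lambda'$ we have $T+C_k+\lambda=T+C_k'$ for another $U_k$-cluster $C_k'$ of $\J$. With $Q'=\bigcap_kC_k'$, it follows that $T+Q+\lambda=T+Q'$ up to a null set. Lemma~\ref{conv}(ii) gives $Q+\lambda+W=Q'+W\subset\J+W$. Thus $\Lambda'$ preserves $\J+W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flag}]
Start with $V_0=\R^n$ and apply Proposition~\ref{step} until the zero subspace is reached. All the $V_i$ are splitting, so (i) holds with the $V_i$-clusters as the sets $C$, by Lemma~\ref{slab}. For (ii), let $M$ be a common multiple of the indices of the subgroups obtained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
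Fix $\J\in\Omega$ and the flag just constructed. We prove the following by downward induction on $i$.
\begin{quote}
For each $V_i$-cluster $C$ of $\J$ there is a packing $C^*\subset\Z^n$ with $T+C^*=T+C$ that is invariant under a subgroup of finite index in $V_i\cap\Z^n$.
\end{quote}
For $i=s$ take $C^*=C$. Let $i<s$, and write $V=V_i$, $U=V_{i+1}$. Choose a subgroup $\Lambda\subset MV_\Z$ of rank $\dim V-\dim U$ with $\Lambda\cap U=\{0\}$.

The set $C$ is a union of $U$-clusters $C'$. Since $\Lambda$ preserves $\J+U$ and $\J\cap(C+V)=C$, it permutes the sets $C'+U$ with $C'\subset C$. The action is free, because each $C'$ has finite width along $U$. It has finitely many orbits, because $C$ meets only finitely many cosets of $\Lambda+U_\Z$. Let $C_1,\dots,C_t$ represent the orbits. By Lemma~\ref{slab}, the regions
$$
T+C_l+\lambda,\qquad 1\le l\le t,\quad\lambda\in\Lambda,
$$
are exactly the regions $T+C'$, each occurring once. They cover $T+C$ and overlap in null sets.

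By induction we have packings $C_l^*$ with $T+C_l^*=T+C_l$, all invariant under one subgroup $\Gamma$ of finite index in $U_\Z$. Then
$$
C^*=\bigcup_{l=1}^t(C_l^*+\Lambda)
$$
is a packing with $T+C^*=T+C$. It is invariant under $\Gamma+\Lambda$, which has finite index in $V_\Z$. This completes the induction.

For $i=0$ the only cluster is $\J$, and $\J^*$ is a fully periodic tiling set in $\Z^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{irr}]
The only $\A$-invariant rational subspaces are $\R^n$ and $\{0\}$. So $s=1$, and every element of $\Omega$ is invariant under $M\Z^n$. Choose $\J\in\Omega$ containing $0$. Since $0\in\D$, both $\sigma^k\J$ and $\sigma^{k+1}\J$ contain $\D_k$. By \eqref{pack}, they agree at every $x\in\Z^n$ with $T+x\subset\A^kT$. For large $k$ these points represent all classes modulo $M\Z^n$. Hence $\sigma(\sigma^k\J)=\sigma^k\J$.
\end{proof}

\section{Remarks and examples}\label{s6}

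\subsection{Limits of the conclusion}
The tiling set in Theorem~\ref{main} cannot always be a lattice. The familiar pair $\A=[4]$, $\D=\{0,1,8,9\}$ gives $T=[0,1]\cup[2,3]$, which has no lattice tiling. Nor can it always be self-replicating.

\begin{example}[{\cite[Example 2.3]{LW2}}]\label{ex}
Let $\A=\left(\begin{smallmatrix}2&1\\0&2\end{smallmatrix}\right)$ and $\D=\{0,3\}\times\{0,1\}$. No fully periodic tiling set in $\Z^2$ is self-replicating; see also \cite[Example 1.4]{AH}. The proof of Corollary~\ref{irr} therefore shows that $s=2$, with $V_1=\R\times\{0\}$. The $V_1$-clusters of $\J\in\Omega$ are its rows, and each row is a coset of $3\Z\times\{0\}$. Repeating one row vertically gives a translate of the tiling set $3\Z\times\Z$.
\end{example}

The proof uses the integrality of $\A$ and $\D$, notably in Lemma~\ref{dilation}. It does not cover self-affine tiles with real data that are not affinely equivalent to integral ones, and we obtain no explicit bound for the period.

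\subsection{Digit sets as tiles of $\Z^n$}
Lai, Lau and Rao \cite{LLR} showed that a tile digit set tiles $\Z^n$. We can now add periodicity, so an aperiodic tile of $\Z^n$ is never a tile digit set.

\begin{corollary}
Every tile digit set tiles $\Z^n$ with a fully periodic complement.
\end{corollary}

\begin{proof}
Take $\J$ from Theorem~\ref{main}. Applying \eqref{fiber} to the tiling set $\sigma\J$ gives $\D\oplus(F\oplus\A\J)=\Z^n$, and $F\oplus\A\J$ is fully periodic.
\end{proof}

\subsection{An explicit level in the theorem of An and He}
For $v\in\Z^n$ put
$$
u_j(v)=\Big|\frac1m\sum_{d\in\D}\exp\bigl(2\pi i\,v\cdot\A^{-j}d\bigr)\Big|^2 .
$$
An and He \cite[Theorems 1.5 and 1.7]{AH} proved that, when $T$ is a tile, the condition
\begin{equation}\label{cover}
u_1(v)\cdots u_N(v)=0\qquad\text{for all }v\in\Z^n\setminus\A^T\Z^n
\end{equation}
holds for all large $N$, and that it implies that $\D_N$ has skew-product form with respect to $\A^N$. They gave an explicit $N$ for $n=1$. A linear recurrence gives one in every dimension.

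\begin{proposition}
If $T$ is a tile, then \eqref{cover} holds for every $N>\#\bigl((T-T)\cap\Z^n\bigr)$.
\end{proposition}

\begin{proof}
Let $E=(T-T)\cap\Z^n$. Put $r_0=\delta_0$ and
$$
r_k(x)=m^{-k}\#\{(d,d')\in\D_k^2:\ d-d'=\A^kx\},\qquad x\in\Z^n .
$$
Each $r_k$ is supported in $E$, and $r_{k+1}(x)=\frac1m\sum_{d,d'\in\D}r_k(\A x+d-d')$. Thus $r_k=R^kr_0$ for a linear map $R$ of $\R^E$. By Parseval's identity,
$$
b_k:=\sum_xr_k(x)=\sum_{v\in\Z^n/(\A^T)^k\Z^n}u_1(v)\cdots u_k(v).
$$
The terms with $v\in\A^T\Z^n$ add up to $b_{k-1}$. So \eqref{cover} is equivalent to $b_N=b_{N-1}$.

Now $b_N-b_{N-1}$ is a fixed linear functional of $R^{N-1}(R-I)r_0$. For $N>\#E$ only the invertible part of $R$ contributes. On that range the sequence therefore satisfies a linear recurrence that can be run backwards. It vanishes for all large $N$, hence on the whole range.
\end{proof}

\end{document}
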